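\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\D{{\mathcal D}}
\def\A{{\mathcal A}}
\def\K{{\mathcal K}}
\def\dist{{\operatorname{dist}}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{The exact range in the Return Times Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Return Times Theorem fails for the pair $(L^p,L^q)$ if one exponent is $1$ and the other is finite, and that it holds in every other case. The transition takes place on the logarithmic scale: the theorem is true for $(L\log^7L,L\log^6L)$ and false for $(L\log^aL,L\log^bL)$ when $a+b<1$.
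\end{abstract}

\maketitle

\section{Introduction}

By a dynamical system we mean a Lebesgue probability space with an invertible measure preserving transformation. It is \emph{aperiodic} if the periodic points form a null set. Given two systems ${\bf X}=(X,\Sigma,\mu,\tau)$ and ${\bf Y}=(Y,{\mathcal F},\nu,\sigma)$, we study the averages
$$A_N(f,g)(x,y)=\frac1N\sum_{v=1}^Nf(\tau^vx)g(\sigma^vy).$$

\begin{definition}
A pair $(U,V)$ of function classes is \emph{good} if for every ${\bf X}$ and $f\in U(X)$ there is a set $X_0\subseteq X$ of full measure with the following property: for all $x\in X_0$, all ${\bf Y}$ and all $g\in V(Y)$, the averages $A_N(f,g)(x,y)$ converge for almost every $y$.

The pair is \emph{strongly bad} if for every aperiodic ${\bf X}$ there are $0\le f\in U(X)$ and a set $X_0$ of full measure with the following property: for all $x\in X_0$ and all aperiodic ${\bf Y}$, some $0\le g\in V(Y)$ satisfies $\limsup_NA_N(f,g)(x,y)=\infty$ for almost every $y$.
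\end{definition}

In this language, Bourgain's Return Times Theorem \cite{Bo1} reads as follows. See \cite{BFKO} and \cite{Ru} for other proofs, and \cite{AP} for a survey.

\begin{theorem}[Bourgain]\label{t:B}
The pair $(L^p,L^q)$ is good if $\frac1p+\frac1q\le1$.
\end{theorem}

Assani, Buczolich and Mauldin \cite{ABM} showed that $(L^1,L^1)$ is not good. Demeter, Lacey, Tao and Thiele \cite{DLTT} went past the line of duality, reaching $p>1$, $q\ge2$. Demeter \cite{Dem} then covered all $p,q>1$ with $\frac1p+\frac1q<\frac32$, and asked for the precise range. This left undecided the triangle $\frac1p+\frac1q\ge\frac32$, where the time-frequency model sums are unbounded, as well as the edges $p=1$ and $q=1$. We answer the question completely.

\begin{theorem}\label{t:main}
Let $1\le p,q\le\infty$. The pair $(L^p,L^q)$ is good if $\min(p,q)>1$ or $\max(p,q)=\infty$. Otherwise it is strongly bad.
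\end{theorem}

There was evidence for a positive answer on the edges. By results of Assani and of Baxter, Jones, Lin and Olsen, convergence holds on both edges, away from the corner $p=q=1$, when the functions $g\circ\sigma^v$ are independent (see \cite[Theorem 1.6]{DLTT}). For general systems, however, no integrability condition short of boundedness can be paired with $L^1$, on either side.

Call $\Phi:[0,\infty)\to[0,\infty)$ a \emph{gauge} if it is nondecreasing, $\Phi(0)=0$ and $\Phi(t)\ge t$. Let $\Phi(L)$ be the class of $f$ with $\int\Phi(|f|)<\infty$. The gauges $t+t^p$ and $t\log^a(e+t)$ give $L^p$ and $L\log^aL$.

\begin{theorem}\label{t:neg}
The following pairs are strongly bad:
\begin{itemize}
\item[(i)] $(\Phi(L),L^1)$, for every gauge $\Phi$;
\item[(ii)] $(L^1,\Psi(L))$, for every gauge $\Psi$, and $(L\log^aL,L^q)$, for $1\le q<\infty$ and $0\le a<\frac1{2q}$;
\item[(iii)] $(L\log^aL,L\log^bL)$, for $a,b\ge0$ with $a+b<1$.
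\end{itemize}
\end{theorem}

The example in \cite{ABM} rests on a counting function which is finite as soon as $f\in L\log\log L$, by \cite{DQ}. So different constructions are needed here. Our next result shows that the losses in (ii) and (iii) are of the correct type.

\begin{theorem}\label{t:pos}
The pair $(L\log^7L,L\log^6L)$ is good. So is $(L\log^aL,L^q)$, for $1<q<\infty$ and $a>\frac7q$.
\end{theorem}

Theorem \ref{t:main} follows from Theorems \ref{t:B}, \ref{t:neg} and \ref{t:pos}. We do not determine the critical powers of the logarithm. Against $L^q$, for instance, we only place the critical $a$ between $\frac1{2q}$ and $\frac7q$.

Theorem \ref{t:pos} comes from the following maximal inequality. We write $f^*(x)$ for the supremum of the averages of $f(\tau^vx)$ over all intervals of integers $v$ containing $0$.

\begin{theorem}\label{t:max}
Let $n\ge1$ be an integer, $R=2^n$ and $f:X\to[0,1]$. There is a set $E\subseteq X$ with $\mu(E)\lesssim1/R$ such that for all $x\notin E$, all ${\bf Y}$ and all $g:Y\to[0,1]$,
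\begin{equation}\label{e:max}
\big\|\sup_NA_N(f,g)(x,y)\big\|_{L^1_y(Y)}\lesssim n^6\Big(f^*(x)\|g\|_1+\frac1R\Big).
\end{equation}
\end{theorem}

Implicit constants are absolute unless a subscript says otherwise.

As in \cite{DLTT} and \cite{Dem}, we estimate pointwise in $x$ outside an exceptional set, and we use Bourgain's multi-frequency maximal inequality. But Fourier analysis is only used to show that $R^{O(1)}$ scales matter (Sections \ref{s:mult} and \ref{s:scales}). Polynomial losses are harmless in that step, which is why the threshold $\frac32$ does not appear. The main estimate (Section \ref{s:point}) relies on positivity. We expand the $n$-th moment of the adjoint of the linearized operator. In effect this replaces the unknown function $g$, which may depend on $x$, by products of translates of $f$. Each product is handled by the John--Nirenberg inequality, whose exponential decay pays for the number of cases. For $n=2$ the expansion is close to the argument in \cite{BFKO}, and products of translates play a similar role in the sifting of Kelley and Meka \cite{KM}.

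The counterexamples are in Section \ref{s:neg}, which can be read independently. The one for (ii) uses a random walk with drift, in the spirit of Konyagin's divergent Fourier series \cite{Ko}. The one for (iii) borrows the idea of a randomized encoding from cryptography \cite{FKN}, \cite{IK}. For comparison, the lower bound near $(L^1,L^1)$ recently obtained for the bilinear Hilbert transform in \cite{AG} is triple logarithmic.

\section{Extrapolation and discretization}

We first run an extrapolation argument of Yano's type.

\begin{proof}[Proof that Theorem \ref{t:max} implies Theorem \ref{t:pos}]
We may assume $f,g\ge0$. Let $f\in L\log^7L$. Write $f=\sum_{j\ge1}2^jf_j$, where $2^jf_j$ is the restriction of $f$ to $\{2^{j-1}<f\le2^j\}$, or to $\{f\le2\}$ if $j=1$. Since $f_j^*\le1$, the maximal ergodic theorem gives $\|f_j^*\|_1\lesssim j\|f_j\|_1+4^{-j}$. Hence $\sum_jj^62^jf_j^*(x)<\infty$ for almost every $x$. By the Borel--Cantelli lemma, almost every $x$ satisfies \eqref{e:max} for $f_j$ and $R=8^m$, for all but finitely many pairs $j\le m$. Fix an $x$ with these two properties, at which Theorem \ref{t:B} applies to every $f_j$.

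Decompose $g\in L\log^6L$ in the same way. For all but finitely many $(i,j)$ we have, with $m=\max(i,j)$,
$$\|\sup_NA_N(f_j,g_i)(x,\cdot)\|_1\lesssim j^6f_j^*(x)\,i^6\|g_i\|_1+m^68^{-m}.$$
Thus $\sum_{i,j}2^{i+j}\sup_NA_N(f_j,g_i)(x,y)<\infty$ for almost every $y$. Each $A_N(f_j,g_i)(x,\cdot)$ converges almost everywhere. By dominated convergence for series, so does $A_N(f,g)(x,\cdot)$.

Now let $f\in L\log^aL$ and $g\in L^q$, with $aq>7$. Choose $1<r<q$ with $ar\ge7$. Put $F_1=f\log^{-a(r-1)}(e+f)\in L\log^7L$ and $F_2=f\log^a(e+f)\in L^1$. By H\"older's inequality,
$$A_N(f1_{f>t},g)\le A_N(F_1,g^r)^{1/r}A_N(F_21_{f>t},1)^{1/r'}.$$
The first factor converges, by the case already proved. By Birkhoff's theorem the second factor has a limit, which tends to $0$ for almost every $x$ as $t\to\infty$ through the integers. Finally $A_N(f1_{f\le t},g)$ converges by Theorem \ref{t:B}.
\end{proof}

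Next we replace $X$ by the set of integers $I_0=[0,2^K)$. Let $I_k(x)$ be the dyadic interval of length $2^k$ containing $x$, and put $J_k(x)=I_{k+3}(x)$. For a dyadic $J$, let $M_J$ be the maximal operator over the dyadic subintervals of $J$, and let $M=M_{I_0}$.

Write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\Z$. For a finitely supported $\kappa$ on $\Z$, set
$$\kappa\star g(y)=\sum_v\kappa(v)g(\sigma^vy),\qquad\widehat\kappa(\theta)=\sum_v\kappa(v)e(-v\theta).$$
The spectral measure $\rho_g$ of $g\in L^2(Y)$ satisfies $\langle\kappa\star g,g\rangle=\int\widehat\kappa\,d\rho_g$ and $d\rho_{\kappa\star g}=|\widehat\kappa|^2d\rho_g$. We use the windows $\phi_k(v)=2^{-k}(1-2^{-k}|v|)_+$, for which
\begin{equation}\label{e:fejer}
\widehat\phi_k(0)=1,\qquad0\le\widehat\phi_k(\theta)\le\min\big(1,(2^k\|\theta\|)^{-2}\big),\qquad|\widehat\phi_k'|\lesssim2^k,\qquad\int_\T\widehat\phi_k=2^{-k}.
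\end{equation}
A scale $0\le k\le K-3$ is \emph{admissible} for $x\in I_0$ if $I_k(x)$ is neither the first nor the last eighth of $J_k(x)$. In that case $x+v\in J_k(x)$ on the support of $\phi_k$. Let $\K(x)$ be the set of admissible scales.

\begin{theorem}\label{t:model}
Let $R=2^n$ and $f:I_0\to[0,1]$. For all $x\in I_0$ outside a set of size $O(|I_0|/R)$, the weight $w(v)=f(x+v)$ satisfies
\begin{equation}\label{e:model}
\big\|\max_{k\in\K(x)}(w\phi_k)\star g\big\|_1\lesssim n^6\Big(Mf(x)\|g\|_1+\frac1R\Big)
\end{equation}
for all ${\bf Y}$ and all $g:Y\to[0,1]$. The constants do not depend on $K$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{t:model} implies Theorem \ref{t:max}]
Call $(x,t)\in X\times I_0$ bad if \eqref{e:model} fails, for some ${\bf Y}$ and $g$, for the function $a\mapsto f(\tau^{a-t}x)$ at the point $t$. Failure is an open condition on the values of this function, so the bad set is measurable. Since $\tau$ preserves $\mu$, its normalized measure is $O(1/R)$. So for $x$ outside a set $E_K$ of measure $O(1/R)$, at most a quarter of the $t$ are bad.

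The weight $w(v)=f(\tau^vx)$ does not depend on $t$, and each $k\le K-3$ is admissible for three quarters of the $t$. Therefore, for $x\notin E_K$,
$$\max_{k\le K-3}(w\phi_k)\star g\le\frac2{|I_0|}\sum_{t\text{ not bad}}\ \max_{k\in\K(t)}(w\phi_k)\star g.$$
The dyadic maximal functions that occur in \eqref{e:model} are at most $f^*(x)$. Also $A_N(f,g)(x,\cdot)\le8(w\phi_k)\star g$ when $2N\le2^k<4N$. It remains to take $E=\liminf_KE_K$ and use monotone convergence.
\end{proof}

In Sections \ref{s:mult}--\ref{s:proof} we fix $f:I_0\to[0,1]$ and $R=2^n$. We may assume $n$ is large, since the left side of \eqref{e:model} is at most $1$.

\section{Maximal multipliers with small symbols}\label{s:mult}

We need the following result from \cite[Section 4]{Bo2}.

\begin{theorem}[Bourgain]\label{t:mf}
Let $\Lambda\subset\T$ consist of at most $D$ points, $D\ge2$, at mutual distances greater than $2^{1-k_0}$. Let $\Omega_k=\{\theta:\dist(\theta,\Lambda)\le2^{-k}\}$. Then
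$$\big\|\sup_{k\ge k_0}|(1_{\Omega_k}\widehat u)^\vee|\big\|_{\ell^2(\Z)}\lesssim(\log D)^2\|u\|_{\ell^2(\Z)}.$$
\end{theorem}

For such a set $\Lambda$ and $Q(v)=\sum_{\lambda\in\Lambda}c_\lambda e(\lambda v)$ with $|c_\lambda|\le1$, it follows that
\begin{equation}\label{e:mf}
\big\|\sup_{k\ge k_0}|(Q\phi_k)\star g|\big\|_2\lesssim(\log D)^2\|g\|_2.
\end{equation}
Indeed, let $m$ equal $c_\lambda$ within distance $2^{-k_0}$ of $\lambda$, and $0$ elsewhere. With $d=\dist(\theta,\Lambda)$, \eqref{e:fejer} gives
$$|\widehat{Q\phi_k}(\theta)-m1_{\Omega_k}(\theta)|\lesssim\min(2^kd,(2^kd)^{-2})+4^{k_0-k}.$$
The sum over $k\ge k_0$ of the squares is bounded uniformly in $\theta$. This proves \eqref{e:mf} on $\Z$, and Calder\'on's transference principle \cite{Ca} proves it on ${\bf Y}$.

In the next lemma the frequencies are arbitrary and the polynomial changes with the scale. All that matters later is that $\frac25<\frac12$.

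\begin{lemma}\label{l:small}
Let $D\ge2$. For $1\le j\le D$, let $\lambda_j\in\T$, $|c_j|\le1$ and $k_j\in\Z$. Put $Q_k(v)=\sum_{j:\,k_j\ge k}c_je(\lambda_jv)$. If $\|\widehat{Q_k\phi_k}\|_\infty\le1$ for all $k$ in a finite set $\K$ of nonnegative integers, then
$$\big\|\max_{k\in\K}|(Q_k\phi_k)\star g|\big\|_2\lesssim D^{2/5}\|g\|_\infty.$$
\end{lemma}

\begin{proof}
Assume $\|g\|_\infty=1$. The points $\lambda_j$ cut $\T$ into at most $D$ gaps. An \emph{event} at scale $k$ is either an index $j$ with $k_j=k$, or a gap whose length $\gamma$ satisfies $D^{-3}\le2^k\gamma\le D^3$. There are $O(D\log D)$ events over all scales. Let $B=D^{1/4}$. Split $[0,\max\K]$ greedily into $O(D\log D/B)$ blocks of consecutive scales, each of which is a single scale or carries at most $B$ events. We ignore the blocks that miss $\K$. A single scale of $\K$ contributes a function of $L^2$ norm at most $1$.

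Consider a block $[k',k'']$ with at most $B$ events. A gap with no event in the block is either \emph{short}, $2^{k''}\gamma<D^{-3}$, or \emph{long}, $2^{k'}\gamma>D^3$. Removing the long gaps splits the frequencies into clusters. Call a cluster \emph{quiet} if none of its indices or gaps has an event in the block. Write $Q_k=Q'+Q_k''$, where $Q'$ collects the terms from the quiet clusters. Note that $Q'$ does not depend on $k\in[k',k'']$.

A quiet cluster has diameter at most $D^{-2}2^{-k''}$. Replacing its frequencies by a single representative, for all quiet clusters, changes $Q'$ by $O(1/D)$ on $|v|\le2^{k''}$. The representatives are $D^32^{-k'}$ separated from each other and from all other clusters. Evaluating $\widehat{Q_k\phi_k}$ at a representative, for some $k\in\K\cap[k',k'']$, shows that its coefficient is $O(1)$. By \eqref{e:mf} and \eqref{e:fejer},
$$\big\|\max_{k'\le k\le k''}|(Q'\phi_k)\star g|\big\|_2\lesssim(\log D)^2,\qquad\|\widehat{Q'\phi_k}\|_\infty\lesssim1\quad(k'\le k\le k'').$$

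There are at most $B$ other clusters, and together they contain at most $B$ gaps that are not short. So their frequencies lie within $2^{-k''}$ of a set $\Lambda''$ of at most $2B$ points. For $k\in\K\cap[k',k'']$ we get
$$|\widehat{Q''_k\phi_k}(\theta)|\lesssim\min\big(1,D(2^k\dist(\theta,\Lambda''))^{-2}\big).$$
By Cauchy--Schwarz and Plancherel, $\|Q''_k\phi_k\|_{\ell^1}\lesssim2^{k/2}(BD^{1/2}2^{-k})^{1/2}=D^{3/8}$. Thus $|(Q''_k\phi_k)\star g|\lesssim D^{3/8}$ pointwise, uniformly over the blocks. We add the remaining contributions in $\ell^2$ over the blocks, and obtain the bound
$$D^{3/8}+(D\log D/B)^{1/2}(\log D)^2\lesssim D^{2/5}.\qedhere$$
\end{proof}

We now approximate $f$ by the greedy algorithm of Frieze and Kannan \cite{FK}, which here takes the place of tree selection. For each $\delta\in\{\frac12,\frac14,\dots\}$ we define trigonometric polynomials $P^\delta_J$ for the dyadic $J\subseteq I_0$, from the top down. Start with $P=0$ if $J=I_0$, and with the polynomial of the parent of $J$ otherwise. As long as some coefficient
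$$\frac1{|J|}\sum_{a\in J}(f-P)(a)e(-\lambda a)$$
exceeds $\delta$ in modulus, add to $P$ the term $ce(\lambda a)$, where $c$ has modulus $\delta$ and the same argument as that coefficient. Let $P_J^\delta$ be the final $P$.

Each step lowers $\sum_J|f-P|^2$ by at least $\delta^2|J|$. Hence the number of terms of $P^\delta_{\{x\}}$, counted with repetition, has mean at most $\delta^{-2}$ over $x\in I_0$. Put $\delta_0=R^{-10}$. Let $E_1$ be the set of $x$ for which this number exceeds $\delta^{-9/4}$ for some $\delta\le\delta_0$. Then $|E_1|\lesssim\delta_0^{1/4}|I_0|\le|I_0|/R$.

Given $x$, write $P_k^\delta(v)=P^\delta_{J_k(x)}(x+v)$ and $P_k=P_k^{\delta_0}$.

\begin{proposition}\label{p:approx}
If $x\notin E_1$, then each $P_k$ has at most $R^{23}$ terms, and for $|g|\le1$,
$$\big\|\max_{k\in\K(x)}|((w-P_k)\phi_k)\star g|\big\|_2\lesssim1/R.$$
\end{proposition}

\begin{proof}
The first claim holds since $\delta_0^{-9/4}\le R^{23}$. The Fourier transform of $(f-P_J^\delta)1_J$ is bounded by $\delta|J|$. By \eqref{e:fejer}, that of $(w-P_k^\delta)\phi_k$ is bounded by $8\delta$ when $k\in\K(x)$. In particular these kernels tend to $0$ with $\delta$. Lemma \ref{l:small} applies to $Q_k=(P_k^{\delta/2}-P_k^\delta)/(12\delta)$, with $D\lesssim\delta^{-9/4}$. Telescoping gives the bound $\sum_{\delta\le\delta_0}\delta\cdot\delta^{-9/10}\lesssim1/R$.
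\end{proof}

\section{Selection of scales}\label{s:scales}

On a long range of scales where $P_k$ is constant, we will compare $w\phi_k$ with a single shorter kernel, averaged over the almost periods of $P_k$. We begin by constructing these averages.

Let $\eta=2^{-s}=R^{-24}$. For a finite $\Lambda\subset\T$, $z\in\T^\Lambda$ and $b\in\Z$, define the \emph{cell} of $b$ by
$$c_z(b)=\big(\lfloor\eta^{-1}\{z_\lambda+\lambda b\}\rfloor\big)_{\lambda\in\Lambda},$$
where $\{\cdot\}$ is the fractional part. Choose $z\in\T^\Lambda$ and $b\in[0,2^k)$ uniformly and independently. Then choose $b'$ uniformly among the points of $[0,2^k)$ that have the same cell as $b$. Let $\beta_k^\Lambda$ be the law of $b'-b$. It is supported where $\|\lambda v\|\le\eta$ for all $\lambda\in\Lambda$. Let $H_k(\Lambda)\le|\Lambda|\log(1/\eta)$ be the Shannon entropy of $c_z(b)$ conditioned on $z$.

\begin{lemma}\label{l:equi}
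$H_k(\Lambda)$ is nondecreasing in $k$. Suppose that $k\ge j+2s$ and $H_k(\Lambda)-H_j(\Lambda)\le\eta^2$. Let $\chi$ be the uniform probability measure on an interval of length $2^{j+s+3}$ containing $0$. Then $\|\beta_k^\Lambda*\chi-\phi_k\|_{\ell^1}\lesssim\eta$.
\end{lemma}

\begin{proof}
Let $j\le k$. Since $z$ is uniform, the entropy of $c_z(b)$ conditioned on both $z$ and $I_j(b)$ is $H_j$. So $H_k-H_j$ is the mutual information of $I_j(b)$ and $c_z(b)$ given $z$, and is nonnegative.

Given $z$, both $b$ and $b'$ are uniform, and $b'$ depends on $b$ only through its cell. Under our hypothesis, the mutual information of $I_j(b)$ and $I_j(b')$ given $z$ is therefore at most $\eta^2$. By Pinsker's inequality, the law of $(I_j(b),I_j(b'))$ is within $O(\eta)$ of uniform in $\ell^1$.

Translating $\chi$ by $O(2^j)$ changes it by $O(\eta)$ in $\ell^1$. So, up to an error $O(\eta)$, the measure $\beta_k^\Lambda*\chi$ is unchanged if we make $b$ and $b'$ independent. Their difference then has law $\phi_k$. Finally $\|\phi_k*\chi-\phi_k\|_{\ell^1}\lesssim2^{j+s-k}\le\eta$.
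\end{proof}

\begin{lemma}\label{l:doob}
Let $\Lambda_0\supseteq\Lambda_1\supseteq\dots\supseteq\Lambda_{K-3}$ and $\beta_k=\beta_k^{\Lambda_k}$. Then $1\ge\widehat\beta_0\ge\widehat\beta_1\ge\dots\ge0$. Moreover, for $1<q<\infty$ and $j\le l$,
$$\big\|\max_k|\beta_k\star g|\big\|_q\le q'\|g\|_q,\qquad\big\|\max_{j\le k\le l}|(\beta_k-\beta_l)\star g|\big\|_2^2\le4\int(\widehat\beta_j-\widehat\beta_l)\,d\rho_g.$$
\end{lemma}

\begin{proof}
On the probability space $Y\times\T^{\Lambda_0}\times I_0$, let $\E_kG(y,z,b)$ be the average of $G(\sigma^{b'-b}y,z,b')$ over the $b'\in I_k(b)$ that have the same $\Lambda_k$-cell as $b$. In the coordinates $(\sigma^{-b}y,z,b)$, which preserve the measure, this is the average in $b$ over the atoms of a partition of $I_0$. The partitions become coarser as $k$ grows. So the $\E_k$ are conditional expectations onto a decreasing sequence of $\sigma$-algebras.

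For $g=g(y)$, the integral of $\E_kg$ in $(z,b)$ is $\beta_k\star g$. Hence $\|\E_kg\|_2^2=\langle\beta_k\star g,g\rangle=\int\widehat\beta_k\,d\rho_g$. Taking for $g$ an eigenfunction of a rotation gives the first claim. The other two follow from the inequalities of Jensen and Doob.
\end{proof}

For a dyadic interval $I$, put
$$B_Ig(y)=\frac1{|I|}\sum_{a\in I}f(a)g(\sigma^ay).$$
It is essential that the collection $\D$ below depends on neither $x$ nor $g$.

\begin{proposition}\label{p:scales}
There are a collection $\D$ of dyadic subintervals of $I_0$ with $\sum_{I\in\D}1_I\le R^{150}$, and a set $E_2$ with $|E_2|\lesssim|I_0|/R$, such that the following holds. For each $x\notin E_2$ and $g:Y\to[0,1]$ there is $g^\sharp\ge0$, with $\|g^\sharp\|_q\le2q'\|g\|_q$ for all $1<q<\infty$, such that
$$\big\|\max_{k\in\K(x)}(w\phi_k)\star g\big\|_1\lesssim\big\|\max_{x\in I\in\D}B_Ig^\sharp\big\|_1+1/R.$$
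\end{proposition}

\begin{proof}
For any $x\in I_0$ and $0\le k\le K-3$, let $d_k$ be the number of terms of $P_k$, and let $\Lambda_k$ be the set of their frequencies. Both are determined by $J_k(x)$, and both decrease as $k$ grows. A \emph{run} is a maximal interval of scales with $d_k\le R^{23}$ on which $d_k$ and $\lfloor\eta^{-2}H_k(\Lambda_k)\rfloor$ are constant. The polynomial $P_k$ is constant along a run. By the monotonicity in Lemma \ref{l:equi}, there are at most $R^{100}$ runs.

Consider a run with lowest scale $j$ and largest admissible scale $l$. We say that $x$ \emph{selects} the intervals $J_k(x)$ with $j\le k\le\min(j+2s,K-3)$, and also $J_l(x)$ if $l$ exists.

Whether $j$ is the lowest scale of a run depends only on $J_{j-1}(x)$, or on $J_0(x)$ if $j=0$. Whether $l$ is the largest admissible scale of a run depends only on $I_l(x)$. So an interval $I$ selected by one point is selected by at least $\eta^2|I|/8$ points. It follows that
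$$\sum_{I\text{ selected}}|I|\le8\eta^{-2}(2s+2)R^{100}|I_0|\le R^{149}|I_0|.$$
Let $E_2$ consist of $E_1$ and of the points lying in more than $R^{150}$ selected intervals. Let $\D$ consist of the selected intervals that are contained in at most $R^{150}$ selected intervals. Then $\D$ and $E_2$ obey the required bounds, and $\D$ contains all intervals selected by any $x\notin E_2$.

Fix $x\notin E_2$. Every scale now belongs to a run. Put $\beta_k=\beta_k^{\Lambda_k}$ and
$$g^\sharp=g+\max_k\beta_k\star g,\qquad G(y)=\max_{x\in I\in\D}B_Ig^\sharp(\sigma^{-x}y).$$
The bound for $g^\sharp$ is in Lemma \ref{l:doob}. If $k\in\K(x)$ and $x$ selects $J_k(x)$, then $(w\phi_k)\star g\le8G$.

Any other $k\in\K(x)$ lies in a run with $j+2s<k<l$. Let $P$ be the polynomial of this run, and let $\chi$ be the uniform probability measure on $J_{j+s}(x)-x$. We have
$$w\phi_k=w\phi_l+(w\chi)*(\beta_k-\beta_l)+\kappa^1_k+\kappa^2_k+\kappa^3_k,$$
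where
\begin{align*}
\kappa^1_k&=(w-P)(\phi_k-\phi_l),\\
\kappa^2_k&=P(\phi_k-\phi_l)-(P\chi)*(\beta_k-\beta_l),\\
\kappa^3_k&=((P-w)\chi)*(\beta_k-\beta_l).
\end{align*}
By positivity, the first two kernels contribute at most $8G+(w\chi)\star g^\sharp\le9G$. We show that the maximal function of each error term has $L^2$ norm $O(1/R)$.

For $\kappa^1_k$ this is Proposition \ref{p:approx}.

For $\kappa^2_k$, note that $|P|\le R^{23}$, and that $|P(\cdot+v)-P|\lesssim R^{23}\eta=1/R$ for $v$ in the support of $\beta_k$. So $(P\chi)*\beta_k$ is within $O(1/R)$ of $P\cdot(\chi*\beta_k)$ in $\ell^1$. By Lemma \ref{l:equi} it is within $O(1/R)$ of $P\phi_k$. The same holds for $l$, so $\|\kappa_k^2\|_{\ell^1}\lesssim1/R$.

For $\kappa_k^3$, note that $j+s$ belongs to the run, so the Fourier transform of $(P-w)\chi$ is bounded by $\delta_0$. Apply Lemma \ref{l:doob} to $((P-w)\chi)\star g$ and sum over the runs, which are disjoint:
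$$\big\|\max_k|\kappa_k^3\star g|\big\|_2^2\le4\delta_0^2\int\sum_{\text{runs}}(\widehat\beta_j-\widehat\beta_l)\,d\rho_g\le4\delta_0^2.\qedhere$$
\end{proof}

\section{Moment estimates outside an exceptional set}\label{s:point}

We first show that, off a very small set, an average of maximal functions is controlled by the maximal function of the average. We write $\langle\psi\rangle_I$ for the mean of $\psi$ on $I$.

\begin{lemma}\label{l:JN}
Let $J$ be a dyadic interval and $\epsilon\in\{\frac14,\frac18,\dots\}$. Let $\psi_u:J\to[0,1]$ be finitely many functions, and let $\psi=\avg_u\psi_u$. Outside a subset of $J$ of size at most $\epsilon|J|$,
$$\avg_uM_J\psi_u\lesssim\log^2(1/\epsilon)\,(M_J\psi+\epsilon).$$
\end{lemma}

\begin{proof}
Let $t,m\in[\epsilon,1]$ be powers of $2$, and let $I\subseteq J$ be dyadic. If $\langle\psi\rangle_I>m$, put $c_I=0$. Otherwise let $c_I$ be $t$ times the proportion of $u$ for which $I$ is a maximal dyadic subinterval of $J$ with $\langle\psi_u\rangle_I>t$.

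For each $u$ these maximal intervals are disjoint. So $\sum_{I\subseteq I'}c_I|I|\le\sum_{I'}\psi\le m|I'|$ whenever $\langle\psi\rangle_{I'}\le m$. Passing to the maximal subintervals with this property, we get $\sum_{I\subseteq I'}c_I|I|\le m|I'|$ for every dyadic $I'\subseteq J$. By the John--Nirenberg inequality, $Z_{t,m}=\sum_Ic_I1_I$ satisfies $|\{Z_{t,m}>\lambda m\}|\lesssim e^{-c\lambda}|J|$. Hence, outside a set of size at most $\epsilon|J|$, we have $Z_{t,m}\lesssim m\log(1/\epsilon)$ for all $t$ and $m$.

At such a point $x$, take the least $m\ge\max(M_J\psi(x),\epsilon)$. Then $Z_{t,m}(x)$ is $t$ times the proportion of $u$ with $M_J\psi_u(x)>t$. So $\avg_uM_J\psi_u(x)\le\epsilon+\sum_tZ_{t,m}(x)$, and the sum has $O(\log(1/\epsilon))$ terms.
\end{proof}

\begin{proposition}\label{p:moment}
Let $\D$ be a collection of dyadic subintervals of $I_0$ with $\sum_{I\in\D}1_I\le R^{150}$. There is a set $E_3$ with $|E_3|\le|I_0|/R$ such that for all $x\notin E_3$, all ${\bf Y}$ and all $g\ge0$,
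$$\big\|\max_{x\in I\in\D}B_Ig\big\|_1\lesssim n^5\Big(Mf(x)+\frac1R\Big)\|g\|_{n/(n-1)}.$$
\end{proposition}

\begin{proof}
We first construct $E_3$. Put $\epsilon=(2R^{151})^{-n}R^{-1}$, so that $\log(1/\epsilon)\lesssim n^2$. Consider the tuples ${\bf J}=(J^1,\dots,J^{n-1})\in\D^{n-1}$ whose intersection $J$ is not empty. For each, fix an index $i_0$ with $J^{i_0}=J$, and let $\Pi=\prod_i|J^i|$. Let $t$ range over the vectors in $\Z^{n-1}$ with $t_{i_0}=0$ and $|t_i|<|J^i|$. There are at most $2^n\Pi/|J|$ of them. Define
$$W_t(a)=\prod_{i=1}^{n-1}(f1_{J^i})(a+t_i),\qquad\psi_{t,u}(b)=f(b)W_t(b+u)\quad(b\in J,\ |u|<|J|).$$
Since $W_t$ is supported in $J$, we have $\sum_u\psi_{t,u}=\|W_t\|_{\ell^1}f$ on $J$. Lemma \ref{l:JN} gives a set $E({\bf J},t)$ of size at most $\epsilon|J|$ such that, for all $x\in J$,
\begin{equation}\label{e:W}
\sum_uM_J\psi_{t,u}(x)\lesssim n^4\Big(Mf(x)\|W_t\|_{\ell^1}+|J|\big(\epsilon+1_{E({\bf J},t)}(x)\big)\Big).
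\end{equation}
On $E({\bf J},t)$ itself we have used the trivial bound $2|J|$. Set
$${\mathcal E}(x)=2^n\sum_{{\bf J}:\,x\in J}\avg_t\big(\epsilon+1_{E({\bf J},t)}(x)\big).$$
Since $\sum_{\bf J}|J|=\sum_x(\sum_{I\in\D}1_I(x))^{n-1}\le R^{150(n-1)}|I_0|$, the mean of ${\mathcal E}$ is at most $R^{-n-1}$. We take $E_3=\{{\mathcal E}>R^{-n}\}$.

Fix $x\notin E_3$. From now on, all intervals belong to $\D$ and contain $x$, so they form a chain. Choose indicator functions $h_I$ of disjoint subsets of $Y$ with $\max_IB_Ig=\sum_Ih_IB_Ig$. The integral of this function is $\int gS\,d\nu$, where
$$S=\sum_IS_I,\qquad S_I=\frac1{|I|}\sum_{b\in I}f(b)\,h_I\circ\sigma^{-b}.$$
It suffices to prove $\|S\|_n\lesssim n^5(Mf(x)+1/R)$. Singling out the shortest interval in each product, we get
\begin{equation}\label{e:expand}
\int S^n\le n\sum_{{\bf J}:\,x\in J}\ \sum_{I\subseteq J}\int S_I\prod_{i=1}^{n-1}S_{J^i}.
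\end{equation}
Fix ${\bf J}$ and put $H_t=\prod_ih_{J^i}\circ\sigma^{-t_i}$, so that $0\le H_t\le1$. Then
\begin{equation}\label{e:prod}
\prod_iS_{J^i}=\frac1\Pi\sum_t\sum_aW_t(a)\,H_t\circ\sigma^{-a}.
\end{equation}
Substituting $a=b+u$ and using the invariance of $\nu$, we find
$$\int S_I\prod_iS_{J^i}=\frac1\Pi\sum_t\sum_u\langle\psi_{t,u}\rangle_I\int(h_I\circ\sigma^u)\,H_t.$$
Now $\langle\psi_{t,u}\rangle_I\le M_J\psi_{t,u}(x)$ and $\sum_Ih_I\circ\sigma^u\le1$. Hence
$$\sum_{I\subseteq J}\int S_I\prod_iS_{J^i}\le\frac1\Pi\sum_t\Big(\sum_uM_J\psi_{t,u}(x)\Big)\int H_t.$$
We insert \eqref{e:W}. By \eqref{e:prod}, $\Pi^{-1}\sum_t\|W_t\|_{\ell^1}\int H_t=\int\prod_iS_{J^i}$, and these integrals add up over ${\bf J}$ to $\int S^{n-1}$. So \eqref{e:expand} becomes
$$\int S^n\lesssim n^5\Big(Mf(x)\int S^{n-1}+{\mathcal E}(x)\Big)\le n^5\big(Mf(x)\|S\|_n^{n-1}+R^{-n}\big).$$
If $\|S\|_n\le1/R$ we are done. Otherwise we divide by $\|S\|_n^{n-1}$.
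\end{proof}

\section{Proof of Theorem \ref{t:model}}\label{s:proof}

Take $\D$ and $E_2$ from Proposition \ref{p:scales}, and $E_3$ from Proposition \ref{p:moment}. Let $x\notin E_2\cup E_3$ and $0\le g\le1$. Since $R^{1/n}=2$,
$$\|g^\sharp\|_{n/(n-1)}\le2n\|g\|_1^{1-1/n}\le4n\Big(\|g\|_1+\frac1R\Big).$$
The two propositions bound the left side of \eqref{e:model} by a constant multiple of
$$n^6\Big(Mf(x)+\frac1R\Big)\Big(\|g\|_1+\frac1R\Big)+\frac1R.$$
As $Mf\le1$ and $\|g\|_1\le1$, this proves \eqref{e:model}, and with it Theorems \ref{t:max} and \ref{t:pos}.

\section{Proof of Theorem \ref{t:neg}}\label{s:neg}

We reduce matters to periodic sequences. A bar denotes the mean over a period.

\begin{lemma}\label{l:transfer}
Let $\Phi,\Psi$ be gauges. Assume that for each $0<\epsilon<1$ there are a periodic $f:\Z\to[0,\infty)$ with $\overline{\Phi(f)}\le\epsilon$, and a periodic set $X'\subseteq\Z$ of density at least $1-\epsilon$, with the following property. For each $x\in X'$ there is a periodic $g:\Z\to[0,\infty)$ with $\overline{\Psi(g)}\le\epsilon$ such that
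\begin{equation}\label{e:big}
\sup_N\frac1N\sum_{v=1}^Nf(x+v)g(y+v)>\frac1\epsilon
\end{equation}
for a set of $y$ of density at least $1-\epsilon$. Then $(\Phi(L),\Psi(L))$ is strongly bad.
\end{lemma}

\begin{proof}
By periodicity, finitely many $g$ suffice, and \eqref{e:big} is achieved with $N$ below some $N(\epsilon)$. Let ${\bf X}$ be aperiodic. Take a Rokhlin tower of measure at least $1-\epsilon$ whose height exceeds $N(\epsilon)/\epsilon$ and is a multiple of the periods of $f$ and $X'$. Let $f_\epsilon$ equal $f(i)$ on level $i$, and $0$ off the tower. Then $\int\Phi(f_\epsilon)\le\epsilon$. Outside a set of measure $3\epsilon$, a point of $X$ lies on a level belonging to $X'$, and not among the top $N(\epsilon)$ levels.

For such a point, copy the corresponding $g$ to a tower in the aperiodic system ${\bf Y}$ in the same way. We obtain $g_\epsilon$ with $\int\Psi(g_\epsilon)\le\epsilon$ and $\sup_NA_N(f_\epsilon,g_\epsilon)>1/\epsilon$ outside a subset of $Y$ of measure $3\epsilon$.

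Let $\epsilon$ run through $\frac12,\frac14,\dots$, and put $f_*=\sup_\epsilon f_\epsilon$. Since $f_\epsilon\to0$ almost everywhere, $\Phi(f_*)\le\sum_\epsilon\Phi(f_\epsilon)$, so $f_*\in\Phi(L)$. By the Borel--Cantelli lemma, for almost every point of $X$ the function $g_\epsilon$ is defined for all small $\epsilon$. Then $g_*=\sup_\epsilon g_\epsilon\in\Psi(L)$, and $\sup_NA_N(f_*,g_*)=\infty$ almost everywhere on $Y$. Each single average is finite, so the upper limit is infinite.
\end{proof}

We fix $\epsilon$ and construct the sequences in each case.

\subsection*{Proof of (i)}
The idea is that a rare local pattern can be repeated independently on many ranges of scales. A Dirac comb $g$ detects it on any one range, at no cost in $L^1$.

Let $\alpha=3\epsilon^{-2}$. Choose an integer $m\ge\Phi(\alpha)/\epsilon$, and put $B=2^{m+1}$ and $q_i=mB^i$. Choose $L$ with $(1-1/B)^L\le\epsilon$. Each integer $a$ has a unique expansion
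$$a\equiv r(a)+\sum_{i=0}^{L-1}d_i(a)q_i\pmod{q_L},\qquad0\le r(a)<m,\quad0\le d_i(a)<B.$$
Let $\gamma(d)=\lfloor\log_2d\rfloor$ for $d\ge1$, and $\gamma(0)=0$. Define
$$F=\Big\{a:\ r(a)+\sum_i\gamma(d_i(a))\equiv0\pmod m\Big\},\qquad f=\alpha1_F.$$
The density of $F$ is $1/m$, so $\overline{\Phi(f)}\le\epsilon$. Let $X'$ be the set of $x$ with $d_i(x)=0$ for some $i$. It has density at least $1-\epsilon$.

For such $x$ and $i$, let $q=q_i$ and $g=\epsilon q1_{q\Z}$, so $\overline g=\epsilon$. Given any $y$, let $a_0\equiv x-y\pmod q$ satisfy $\lfloor a_0/q\rfloor=\lfloor x/q\rfloor$. The integers $a=a_0+dq$, $0\le d<B$, differ only in the digit $d_i(a)=d$. So there is $1\le k\le m$ such that $a\in F$ whenever $2^k\le d<2^{k+1}$. For these $2^k$ points, $v=a-x$ satisfies $1\le v\le2^{k+1}q$ and $y+v\in q\Z$. The average with $N=2^{k+1}q$ is thus at least $\alpha\epsilon/2>1/\epsilon$. \qed

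\medskip
The other two constructions share some notation. Let $n$ be a large multiple of $4$, and cut $\Z$ into the \emph{blocks} $[jT,(j+1)T)$, with $T$ to be chosen. Write $j_0,\dots,j_{n-1}$ for the lowest $n$ binary digits of $j$. Let $x$ lie in block $\xi$. If $\xi_k=0$, let $\A_k(\xi)$ be the dyadic interval of length $2^k$ just to the right of the one containing $\xi$. Its elements $j$ agree with $\xi$ above position $k$, have $j_k=1$, and have arbitrary lower digits. Note that
\begin{equation}\label{e:block}
1\le a-x\le2^{k+1}T\quad\text{whenever $a$ lies in a block }j\in\A_k(\xi).
\end{equation}
For a proportion $1-o(1)$ of the $\xi$, at least $n/4$ of the digits $\xi_0,\dots,\xi_{n-1}$ vanish. We only consider such $\xi$.

\subsection*{Proof of (ii)}
We treat both claims together, taking $a=0$ in the first and $\Psi(t)=t+t^q$ in the second. Let $T=n^n$, and let $F$ consist of the points $x_j=jT+\sum_{i<n}j_in^i$, one in each block. Given $\xi$, put
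$$\theta=\frac8n\sum_{i<n:\ \xi_i=0}n^{-i}.$$
Then $\theta T\in\Z$, and $\theta n^i\equiv\frac8n1_{\xi_i=0}+O(n^{-2})\pmod1$ for $i<n$. Thus
$$\theta x_j\equiv\frac8n\#\{i<n:\ \xi_i=0,\ j_i=1\}+O(1/n)\pmod1.$$
Let $1\le r\le n/4$, and let $k$ be the position of the $r$-th lowest zero digit of $\xi$. For $j$ uniform in $\A_k(\xi)$, the count above is $1$ plus a sum of $r-1$ independent fair bits. By Chebyshev's inequality,
$$\Big\|\theta x_j-\frac{4(r+1)}n\Big\|\lesssim n^{-1/2}\quad\text{for at least half of the }j\in\A_k(\xi).$$

Let $G=\{b:\|\theta b+\omega\|\le Cn^{-1/2}\}$, where $C$ is a large absolute constant. By averaging, we can choose $\omega$ so that this periodic set has density at most $2Cn^{-1/2}$. Given any $y$, choose $r$ with $\|\theta(y-x)+\omega+4(r+1)/n\|\le4/n$. Then $y+x_j-x\in G$ for at least half of the $j\in\A_k(\xi)$. By \eqref{e:block}, the average of $1_F(x+v)1_G(y+v)$ with $N=2^{k+1}T$ is at least $1/(4T)$.

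Put ${\mathcal L}=\log(e+T)\lesssim n\log n$, and take
$$f=\epsilon T{\mathcal L}^{-a}1_F,\qquad g=5\epsilon^{-2}{\mathcal L}^a1_G.$$
Then \eqref{e:big} holds for all $y$, and $\overline{f\log^a(e+f)}\le\epsilon$. Finally $\overline{\Psi(g)}\lesssim n^{-1/2}\Psi(5\epsilon^{-2}{\mathcal L}^a)$, which in both cases tends to $0$ as $n\to\infty$. \qed

\subsection*{Proof of (iii)}
We will construct $F$ and moduli $T_\xi$ such that, for most $j\in\A_k(\xi)$, reduction modulo $T_\xi$ is exactly $2^{k+1}$ to one on the points of $F$ in block $j$. This multiplicity cancels the length of the average, so all scales contribute at the same height.

Let $\ell=\lceil3\log_2n\rceil$. For $0\le i<n$ and $0\le j<2^n$, let $h_i(j)\in\{0,1\}^\ell$ depend only on $i$ and $\lfloor j/2^i\rfloor$. Extend $h_i$ with period $2^n$. If $j\in\A_k(\xi)$, then $h_i(j)=h_i(\xi)$ for $i>k$. Call $j$ \emph{faithful} if $h_i(j)\ne h_i(\xi)$ for all $i\le k$.

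If the values of the $h_i$ are chosen independently and uniformly, a given $j\in\A_k(\xi)$ is unfaithful with probability at most $n^{-2}$. By Markov's inequality and a union bound over $k$, we can fix the $h_i$ so that a proportion $1-o(1)$ of the $\xi$ have the following property: at least half of each $\A_k(\xi)$ is faithful. Let $X'$ be the union of the blocks $\xi$ that have this property and at least $n/4$ zero digits.

For each $j$ and each $r=(r_{i,m})\in{\mathbb F}_2^{n\ell}$, define labels
$$L_{i,m,c}(j,r)=\begin{cases}r_{i,m}&\text{if }c=h_i(j)_m,\\ \sum_{m'>m}r_{i,m'}&\text{otherwise,}\end{cases}\qquad0\le i<n,\quad1\le m\le\ell,\quad c\in\{0,1\}.$$
We say that $\xi$ \emph{reads} the labels with $c=h_i(\xi)_m$. For fixed $j$ and $\xi$, the labels read form a linear function of $r$. We compute its kernel.

Fix $i$, and let $m_1<\dots<m_d$ be the places where $h_i(j)$ and $h_i(\xi)$ differ. The equations at the other places say that $r_{i,m}=0$ there. The equation at $m_d$ is then trivial. Those at $m_{d-1},\dots,m_1$ give $r_{i,m_d}=\dots=r_{i,m_2}=0$, and $r_{i,m_1}$ is free. So the index $i$ contributes one dimension to the kernel if $h_i(j)\ne h_i(\xi)$, and none otherwise. For a faithful $j\in\A_k(\xi)$, the kernel has exactly $2^{k+1}$ elements.

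Let $p_{i,m,c}$ enumerate the first $2n\ell$ odd primes, and put
$$T=2^n\prod_{i,m,c}p_{i,m,c},\qquad T_\xi=2^n\prod_{i,m}p_{i,m,h_i(\xi)_m}.$$
Then ${\mathcal L}=\log(e+T)\lesssim n\log^2n$. Regard the labels as integers $0$ or $1$. For each $j$ and $r$, place in $F$ the unique point of block $j$ that is congruent to $j$ modulo $2^n$ and to $L_{i,m,c}(j,r)$ modulo each $p_{i,m,c}$. The labels determine $r$, so $F$ has density $\alpha=2^{n\ell}/T$.

Let $x\in X'$ lie in block $\xi$, and let $j\in\A_k(\xi)$ be faithful. The points of $F$ in block $j$ fall into $2^{n\ell-k-1}$ residue classes modulo $T_\xi$, with $2^{k+1}$ points in each. If $x-y$ lies in one of these classes, \eqref{e:block} gives
\begin{equation}\label{e:height}
\sup_N\frac1N\sum_{v=1}^N1_F(x+v)1_{T_\xi\Z}(y+v)\ge\frac{2^{k+1}}{2^{k+1}T}=\frac1T.
\end{equation}
Different $j\in\bigcup_k\A_k(\xi)$ are distinct modulo $2^n$, so they give different classes. Each $k$ with $\xi_k=0$ therefore supplies at least $2^{n\ell-2}$ new classes. So \eqref{e:height} holds on a set of $y$ with period $T_\xi$ and density $\rho\ge n2^{n\ell}/(16T_\xi)$.

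By a random choice, some $\lceil\rho^{-1}\log(1/\epsilon)\rceil$ translates of this set cover a set of density at least $1-\epsilon$. Let $G$ be the union of the corresponding translates of $T_\xi\Z$. Its density is at most $\beta=C_\epsilon/(n2^{n\ell})$, where $C_\epsilon\ge1$ depends only on $\epsilon$. With $1_G$ in place of $1_{T_\xi\Z}$, \eqref{e:height} holds for a set of $y$ of density at least $1-\epsilon$. Take
$$f=\epsilon\alpha^{-1}{\mathcal L}^{-a}1_F,\qquad g=\epsilon\beta^{-1}{\mathcal L}^{-b}1_G.$$
Both functions are at most $T$, so $\overline{f\log^a(e+f)}\le\epsilon$ and $\overline{g\log^b(e+g)}\le\epsilon$. For the $y$ just described, the supremum in \eqref{e:big} is at least
$$\frac{\epsilon^2}{\alpha\beta T{\mathcal L}^{a+b}}\gtrsim_\epsilon\frac n{(n\log^2n)^{a+b}}.$$
Since $a+b<1$, this exceeds $1/\epsilon$ for large $n$. \qed

\end{document}
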